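# Pruning Cannot Find Large Cliques Fast: Lower Bounds for Clique Search in Sparse Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backtracking algorithms find $k$-cliques in a graph with $m$ edges and degeneracy $s$ with $m\,s^{O(k)}$ work, and better pruning criteria have repeatedly lowered the base of this exponential. We prove that pruning cannot remove the linear dependence of the exponent on $k$. For every sufficiently large $k\le n^{1/1000}$, we construct an explicit $n$-vertex graph without a $k$-clique for which every cutting planes proof of this fact has $n^{\Omega(k)}$ lines. The proof may reuse lines and have arbitrary real coefficients. In particular, general resolution needs size $n^{\Omega(k)}$ for $k$-clique in the worst case. It follows that any combination of branching, edge deletion, coloring bounds and memoization needs $m\,s^{\Omega(k)}$ work on $s$-degenerate graphs, whatever its depth. The bounds are unconditional and optimal up to the constant in the exponent. The main tool is a dag-like lifting theorem for the inner product.

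## 1 Introduction

Searching for cliques is a basic task in network analysis. The problem is NP-hard, but real networks tend to be sparse, and sparsity helps. In a graph of degeneracy $s$, all $k$-cliques can be listed with $m\,s^{O(k)}$ work by growing a clique and discarding the branches that cannot be completed [7, 9, 25].

Progress on this approach has come from better ways to discard branches. Gianinazzi, Besta, Schaffner and Hoefler [13] introduced a pruning criterion on edges that gives $O\big(km(\frac{s+3-k}{2})^{k-2}\big)$ work. They asked whether the work can be reduced further for non-constant $k$, for example by growing the clique by larger motifs. The central case of this question is whether some way of pruning achieves $m\,s^{o(k)}$ on graphs with few or no $k$-cliques.

The usual reason to doubt this is the Exponential Time Hypothesis [6]. A refutation of that hypothesis has now been announced [22], which makes unconditional evidence more important. We give such evidence for a class of algorithms that contains the backtracking algorithms above and allows much more.

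### 1.1 Preliminaries

A graph $G=(V,E)$ has $n$ vertices and $m$ edges, and $N(v)$ is the neighborhood of $v$. Logarithms are binary.

**Sparse Graphs.** The *degeneracy* of $G$ is the least $s$ such that every subgraph has a vertex of degree at most $s$. Arboricity and community degeneracy [13] are at most $s$, so our lower bounds also hold in terms of those parameters.

**$k$-Cliques and Cutting Planes.** Introduce a variable $t_v\in\{0,1\}$ for each vertex, and write $t(U)=\sum_{v\in U}t_v$. The graph has a $k$-clique exactly if the following *axioms* have a common solution:
$$t(V)\ge k,\qquad t_u+t_v\le 1\quad\text{for all distinct non-adjacent }u,v. \tag{1}$$
A *cutting planes refutation* is a sequence of linear inequalities with real coefficients, called *lines*. Each line is an axiom, or holds at every 0/1 point that satisfies two earlier lines. The last line has no 0/1 solution. This is the *semantic* version of cutting planes [11], which contains the usual syntactic version. Clauses are linear inequalities, so resolution is a special case.

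**Model of Computation.** We measure a search by the reasoning with which it excludes a $k$-clique. The search maintains a *current graph* $G'$, initially $G$, with neighborhoods $N'$. It also maintains a list of recorded *claims*. The claim $(U,c)$ asserts that no $k$-clique of $G$ has $c$ or more vertices in $U$. A claim is *available* in either of two cases:

- $G'[U]$ can be properly colored with $c-1$ colors.
- Some recorded claim $(U',c')$ has $U\subseteq U'$ and $c'\le c$.

There are two kinds of steps.

- *Vertex step.* If $v\in U$ and both $(U\setminus\{v\},c)$ and $(U\cap N'(v),c-1)$ are available, record $(U,c)$.
- *Edge step.* If $uv$ is an edge of $G'$ and $(N'(u)\cap N'(v),k-2)$ is available, delete $uv$ from $G'$.

A *pruning certificate* is a sequence of steps after which $(V,k)$ is available. Only steps are counted. Choosing the best branching order, finding optimal colorings and looking up earlier results are all free.

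### 1.2 Related Work

Chiba and Nishizeki [7] gave the first $k$-clique listing algorithm for sparse graphs. It was refined and parallelized by Danisch et al. [9], Shi et al. [25] and Gianinazzi et al. [13]. Maximum clique solvers add coloring bounds [27] and reuse solved subproblems [23]. Fast matrix multiplication improves the constant in the exponent [8, 21]. It is not a form of pruning, and our bounds do not apply to it.

Lower bounds for clique search go back to Chvátal [5]. Beyersdorff, Galesi and Lauria [3] proved an $n^{\Omega(k)}$ bound for tree-like resolution. Atserias et al. [1] extended it to regular resolution on random graphs. The question for general resolution was raised in [3, 4] and left open in [1]. Pang [24] obtained weaker exponential bounds for general resolution when $k$ is polynomial in $n$. An $n^{\Omega(k)}$ bound is also known for Sherali–Adams with small coefficients [10]. To our knowledge, no $n^{\Omega(k)}$ bound was known for general resolution or for cutting planes with one variable per vertex, on any family of graphs.

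Our proof builds on *lifting*, which turns lower bounds on queries into lower bounds on communication. Garg, Göös, Kamath and Sokolov [12] proved a lifting theorem for dag-like proofs, including cutting planes, and Lovett et al. [20] sharpened it. These theorems use the index function, whose two inputs have exponentially different lengths. In our construction that would give only $(\log n)^{\Omega(k)}$. Chattopadhyay et al. [15] proved tree-like lifting for balanced functions such as the inner product, using the notion of density from [14].

### 1.3 Our Contributions

There are absolute constants $\varepsilon>0$ and $k_0$ for which the following two theorems hold.

**Theorem 1.** *For all sufficiently large $n$ and all $k$ with $k_0\le k\le n^{1/1000}$, there is an explicit $n$-vertex graph without a $k$-clique for which every cutting planes refutation of (1) has at least $n^{\varepsilon k}$ lines. The same bound holds for resolution refutations of the standard CNF encodings of $k$-clique.*

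**Theorem 2.** *For all sufficiently large $s$ and all $k$ with $k_0\le k\le s^{1/1000}$, there are arbitrarily large graphs of degeneracy at most $s$, without a $k$-clique, for which every pruning certificate has at least $m\,s^{\varepsilon k}$ steps.*

Theorem 2 matches the work bounds of [7, 9, 13, 25] up to the constant in the exponent, even though the output is empty. Table 1 compares Theorem 1 with earlier lower bounds. We have not optimized $\varepsilon$, which is very small.

| Proof system | Graphs | Clique size | Lower bound |
|---|---|---|---|
| Tree-like resolution [3] | random | constant $k$ | $n^{\Omega(k)}$ |
| Regular resolution [1] | random | $k\ll n^{1/4}$ | $n^{\Omega(k)}$ |
| Resolution [24] | random | $k=n^{\gamma}$, $\gamma<1/3$ | $2^{k^{1-o(1)}}$ |
| **Resolution and cutting planes (§2)** | explicit | $k_0\le k\le n^{1/1000}$ | $n^{\Omega(k)}$ |
| **Pruning certificates (§4)** | explicit, $s$-degenerate | $k_0\le k\le s^{1/1000}$ | $m\,s^{\Omega(k)}$ |

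*Table 1: Lower bounds for excluding a $k$-clique. The earlier bounds are average-case, and ours are worst-case.*

Both results follow from a dag-like lifting theorem for the inner product (Theorem 3). We take the framework from [12], in particular the removal of a few exceptional inputs at every line. Lemma 4 adapts the simulation of [15]. The new ingredient is Lemma 5. It shows that two players can locate a large, well-spread rectangle inside any line by a *short conversation*. That conversation can be simulated like any tree-like protocol, which removes the need for the index function.

## 2 Hard Graphs for Clique Search

We first describe the idea. Take an unsatisfiable system of parity constraints on an expander, and replace each variable by the inner product of a vector held by Alice and a vector held by Bob. The vertices of our graph are the local views of the two players. A $k$-clique would combine into a solution of the system, so none exists.

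Given a short refutation, we walk from its last line towards the axioms. We keep a large rectangle of inputs that all violate the current line. On this rectangle only a few inner products are determined, and their values are locally consistent. Moving to a premise determines more inner products, so we must regularly replace the rectangle by a fresh one that determines fewer. If this is always possible, we reach an axiom, and no such rectangle violates an axiom.

### 2.1 Graph Construction

For every positive integer $a$, the Margulis–Gabber–Galil graph is an explicit 8-regular multigraph on $a^2$ nodes with second eigenvalue at most $5\sqrt2$ [17, Theorem 8.2]. Let $\Gamma$ be this graph for $a=\lfloor\sqrt{k/2}\rfloor$, with loops removed, and let $\nu=a^2$. By the Cheeger inequality, the set $\partial Q$ of edges leaving a set $Q$ of nodes satisfies
$$|\partial Q|\ge 0.4\,|Q|\qquad\text{whenever }|Q|\le\nu/2. \tag{2}$$

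Number the edges of $\Gamma$ by $[\ell]$, where $\ell\le4\nu\le2k$. Let $E(u)$ be the set of edges at node $u$. Choose bits $r_u$ with odd sum. The *Tseitin constraints* on $z\in\mathbb F_2^\ell$ are
$$\sum_{i\in E(u)}z_i=r_u\qquad\text{for every node }u. \tag{3}$$
They are unsatisfiable, because their sum reads $0=1$.

Let $b=\lfloor\frac18\log(n/k)\rfloor$ and $\Lambda=\mathbb F_2^b$. For each node $u$, the graph $G$ has two independent sets $L_u$ and $R_u$, each a copy of $\Lambda^{E(u)}$. The edges are as follows.

- For $u\ne u'$, a vertex of $L_u$ and a vertex of $L_{u'}$ are adjacent if they agree on $E(u)\cap E(u')$. The same rule applies to $R_u$ and $R_{u'}$.
- For $u\ne u'$, all of $L_u$ is adjacent to all of $R_{u'}$.
- Vertices $\alpha\in L_u$ and $\beta\in R_u$ are adjacent if $\sum_{i\in E(u)}\langle\alpha_i,\beta_i\rangle=r_u$.

Add $k-2\nu$ *universal* vertices, adjacent to each other and to all the vertices above. This gives a $k$-partite graph with at most $k2^{8b}\le n$ vertices. Pad it to $n$ vertices with isolated ones.

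For $x,y\in\Lambda^\ell$, define $z(x,y)\in\mathbb F_2^\ell$ by $z(x,y)_i=\langle x_i,y_i\rangle$. A $k$-clique would have one vertex in every part. Its vertices in the sets $L_u$ would be the restrictions of a single $x$, and those in the sets $R_u$ the restrictions of a single $y$. Then $z(x,y)$ would satisfy (3). Hence $G$ has no $k$-clique.

### 2.2 From Refutations to Threshold Sets

Consider any system of constraints on $z\in\mathbb F_2^\ell$. A *threshold set* is a set of the form
$$\{(x,y)\in\Lambda^\ell\times\Lambda^\ell: f(x)+g(y)<0\}$$
for real functions $f$ and $g$. It is *initial* if there is a single constraint that $z(x,y)$ violates for all its members $(x,y)$.

A *threshold refutation* of length $L$ is a sequence $H_1,\dots,H_L$ of threshold sets with $H_L=\Lambda^\ell\times\Lambda^\ell$, in which every set is initial or is contained in the union of two earlier sets.

A *safe family of width $w$* is a nonempty family of partial assignments to $z$, called *safe*, with four properties:

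1. Each assigns at most $w$ variables.
2. Every restriction of a safe assignment is safe.
3. A safe assignment extends to a safe assignment on any superset of its domain of size at most $w$.
4. A safe assignment satisfies every constraint whose variables it all assigns.

Such families characterize resolution width [2].

**Theorem 3.** *Let $\ell\ge2$ and $b\ge80\log(4\ell)$. Suppose that a system of constraints, each on at most $w/2$ variables, has a safe family of width $w$. Then every threshold refutation has length greater than $2^{bw/20000-2}$.*

**Proof of Theorem 1.** We first give the standard safe family for (3). Let $w=\lfloor\nu/10\rfloor$. For $|I|\le w$, let $\mathcal Q(I)$ consist of the node sets $Q$ with $|Q|\le\nu/2$ and $\partial Q\subseteq I$. Call an assignment on $I$ safe if
$$\sum_{i\in\partial Q}z_i=\sum_{u\in Q}r_u\qquad\text{for all }Q\in\mathcal Q(I).$$
The empty assignment is safe by (2). Properties 1, 2 and 4 are immediate.

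For Property 3, let $I\subseteq I'$ with $|I'|\le w$. By (2), the members of $\mathcal Q(I')$ have size at most $\nu/4$. So $\mathcal Q(I')$ is closed under symmetric difference, and its equations are closed under addition. Any one of them with no variable in $I'\setminus I$ comes from $\mathcal Q(I)$, and so already holds. The linear system for the new variables is therefore solvable.

Next, associate with $(x,y)$ the set of $k$ vertices consisting of $x_{E(u)}\in L_u$ and $y_{E(u)}\in R_u$ for all $u$, together with the universal vertices. Let $t$ be the indicator vector of this set. Each $t_v$ depends on $x$ alone or on $y$ alone, so the pairs that violate a given line form a threshold set.

The only axioms that can be violated are those for non-edges between $L_u$ and $R_u$. Violating such an axiom violates the constraint of $u$. Hence a cutting planes refutation gives a threshold refutation of the same length.

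The standard CNF encodings have variables that describe the $j$-th vertex of the clique, in unary or in binary. Number the vertices part by part, and let the $j$-th vertex be the one chosen in the $j$-th part. Again every variable depends on one player only, and only the clauses for those non-edges can be violated. So the same argument applies to resolution.

Finally, for $k\le n^{1/1000}$ and large $n$, we have $b\ge\frac19\log n\ge80\log(8k)\ge80\log(4\ell)$. For $k\ge k_0$, we have $w\ge\max(16,k/160)$. Theorem 3 gives the bound $n^{\Omega(k)}$. ∎

### 2.3 Size Analysis

For the rest of Sections 2 and 3, assume the hypotheses of Theorem 3. Note that $b\ge240$.

A nonempty set $A\subseteq\Lambda^\ell$ is *$\rho$-dense outside $I$* if a uniformly random $x\in A$ satisfies
$$\Pr[x_S=\alpha]\le2^{-\rho b|S|}\qquad\text{for all }S\subseteq[\ell]\setminus I\text{ and }\alpha\in\Lambda^S.$$
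If all members of $A$ agree on $I$, we say that $A$ is *constant on $I$*. Its *deficiency* is then
$$D(A,I)=b(\ell-|I|)-\log|A|\ \ge 0.$$
For sets $A$ and $B$ that are constant on $I$, define the *potential*
$$\Psi(A,B,I)=D(A,I)+D(B,I)+\tfrac b{20}|I|.$$
The triple $(A,B,I)$ is a *state* if $A$ and $B$ are constant on $I$, both are $0.9$-dense outside $I$, and the common value of $z(x,y)_I$ on $A\times B$ is safe.

Section 3 proves the following two lemmas. The first says that a state survives one bit of communication from each player.

**Lemma 4 (Halving).** *Let $(A,B,I)$ be a state of potential $\Psi\le bw/20-4$. Let $A'\subseteq A$ and $B'\subseteq B$ contain at least half of $A$ and of $B$, respectively. Then there is a state $(A'',B'',I'')$ with $A''\subseteq A'$, $B''\subseteq B'$ and potential at most $\Psi+4$.*

The second lets us reset the potential.

**Lemma 5 (Renewal).** *Let $X,Y\subseteq\Lambda^\ell$, let $f$ and $g$ be real functions on $\Lambda^\ell$, and let $\Delta\ge0$. There are subsets $X'\subseteq X$ and $Y'\subseteq Y$, each omitting at most $2^{b\ell-\Delta}$ elements, and a deterministic protocol on $X'\times Y'$ with at most $242(\Delta+1)$ bits, with the following property. On input $(x,y)$, the transcript determines a set $I$ and the values $x_I$ and $y_I$, and there are sets*
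$$A\subseteq\{x'\in X: x'_I=x_I,\ f(x')\le f(x)\},\qquad B\subseteq\{y'\in Y: y'_I=y_I,\ g(y')\le g(y)\}$$
*that are $0.9$-dense outside $I$ and satisfy $\Psi(A,B,I)\le4(\Delta+1)$.*

We also use one consequence of Lemma 7 below. If $(A,B,I)$ is a state and $J$ is disjoint from $I$, then $z(x,y)_J$ takes every value on $A\times B$.

**Proof of Theorem 3.** Define $\Delta$ by $\Delta+1=bw/20000$. Suppose that $H_1,\dots,H_L$ is a threshold refutation with $L\le2^{\Delta-1}$. In particular, $\Delta\ge0$. Let $f_j$ and $g_j$ be the functions that define $H_j$.

Start with $X_0=Y_0=\Lambda^\ell$. Let $X_j$ and $Y_j$ be the subsets that Lemma 5 gives for $X_{j-1},Y_{j-1},f_j,g_j$. These sets decrease with $j$, and each contains at least half of $\Lambda^\ell$.

Call a state $(A,B,I)$ a *witness for $j$* if
$$A\subseteq X_{j-1},\qquad B\subseteq Y_{j-1},\qquad A\times B\subseteq H_j,\qquad \Psi(A,B,I)\le4(\Delta+1).$$
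The triple $(\Lambda^\ell,\Lambda^\ell,\emptyset)$ is a state of potential $0$. Applying Lemma 4 to it with the subsets $X_{L-1}$ and $Y_{L-1}$ gives a witness for $L$. Let $j$ be the least index with a witness $(A,B,I)$.

*The set $H_j$ is not initial.* We have $|I|\le80(\Delta+1)/b\le w/2$. So, for any given constraint, the safe assignment on $I$ extends safely to the variables of that constraint. Some $(x,y)\in A\times B$ realizes this extension, and this pair satisfies the constraint.

*Moving to a premise.* Hence $H_j\subseteq H_p\cup H_q$ for some $p,q<j$. Let $\phi$ be a median value of $f_p$ on $A$, and $\gamma$ a median value of $g_p$ on $B$.

- If $\phi+\gamma<0$, take $A'=\{x\in A:f_p(x)\le\phi\}$ and $B'=\{y\in B:g_p(y)\le\gamma\}$. Then $A'\times B'\subseteq H_p$.
- Otherwise, reverse both inequalities. Then $A'\times B'$ avoids $H_p$, so it lies in $H_q$.

In either case, $A'$ and $B'$ contain at least half of $A$ and $B$. Rename the premise that contains $A'\times B'$ to $p$. Lemma 4 gives a state whose rectangle lies in $H_p$ and whose potential is at most $4(\Delta+1)+4$.

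*Renewing the state.* This rectangle lies in $X_{j-1}\times Y_{j-1}\subseteq X_p\times Y_p$. So the protocol that Lemma 5 gives for line $p$ is defined on it. Follow the protocol bit by bit. At each bit, keep the inputs of the speaker that give the more common answer, and apply Lemma 4. The potential never exceeds
$$4(\Delta+1)+4+4\cdot242(\Delta+1)\le976(\Delta+1).$$
Since $bw/20=1000(\Delta+1)$, Lemma 4 is always applicable. We end with a state $(A^*,B^*,I^*)$ on which the transcript is constant.

Let $I'$ be the set that this transcript determines. The set $A^*$ is constant on $I'$ and dense outside $I^*$, so $I'\subseteq I^*$. Pick any $(x,y)\in A^*\times B^*$. Then $z(x,y)_{I'}$ is a restriction of a safe assignment, so it is safe.

Let $\tilde A\subseteq X_{p-1}$ and $\tilde B\subseteq Y_{p-1}$ be the sets that Lemma 5 gives for $(x,y)$. Then $(\tilde A,\tilde B,I')$ is a state of potential at most $4(\Delta+1)$. Every $(x',y')\in\tilde A\times\tilde B$ satisfies
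$$f_p(x')+g_p(y')\le f_p(x)+g_p(y)<0.$$
So this state is a witness for $p<j$, a contradiction. ∎

## 3 Combinatorics

This section proves Lemmas 4 and 5. We begin with two standard facts about density.

**Observation 6.** *Let $A\subseteq\Lambda^\ell$ be nonempty, and let $I\subseteq[\ell]$.*

*(a) If $A$ is $\rho$-dense outside $I$, then every subset with at least half its elements is $(\rho-0.01)$-dense outside $I$.*

*(b) For every $\rho$, there are a set $J\subseteq[\ell]\setminus I$ and a value $\alpha$ such that $\{x\in A:x_J=\alpha\}$ has at least $2^{-\rho b|J|}|A|$ elements and is $\rho$-dense outside $I\cup J$.*

*Proof.* Part (a) holds because $2\le2^{0.01b}$. For (b), take an inclusion-maximal $J$ for which some $\alpha$ meets the size bound. The empty set qualifies, so such a $J$ exists. A violation of density would allow us to enlarge $J$. ∎

### 3.1 Halving a State

The next lemma is a version of the bound on dangerous values in [15].

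**Lemma 7.** *Let $A$ be $0.89$-dense and $B$ be $0.8$-dense outside $I$. Then at least half of the elements $y\in B$ are* balanced for $A$ *in the following sense. For every $J\subseteq[\ell]\setminus I$ and every $\zeta\in\mathbb F_2^J$, the set $\{x\in A:z(x,y)_J=\zeta\}$ has at least $2^{-|J|-1}|A|$ elements and is $0.8$-dense outside $I\cup J$.*

*Proof.* Let $x$ be uniform in $A$. Take disjoint sets $S,T\subseteq[\ell]\setminus I$ of sizes $\sigma$ and $\tau$, and a value $\alpha\in\Lambda^S$. Define
$$h_{S,\alpha,T}(y_T)=\mathbb E_x\Big[\mathbf 1[x_S=\alpha]\,(-1)^{\sum_{i\in T}\langle x_i,y_i\rangle}\Big].$$
By Parseval's identity and the density of $A$,
$$\sum_{y_T}h_{S,\alpha,T}(y_T)^2=2^{b\tau}\sum_{\beta\in\Lambda^T}\Pr[x_S=\alpha,\ x_T=\beta]^2\le2^{0.11b\tau}\,2^{-1.78b\sigma}.$$
So the inequality
$$|h_{S,\alpha,T}(y_T)|\le(4\ell)^{-\tau}\,2^{-0.89b\sigma} \tag{4}$$
fails for at most $(16\ell^22^{0.11b})^\tau$ values of $y_T$. By the density of $B$, it fails for at most a fraction $(16\ell^22^{-0.69b})^\tau$ of $B$.

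We require (4) whenever $\tau\ge\max(1,2\sigma)$. For a given $\tau$, there are at most $\ell^\tau$ choices of $T$ and at most $2(\ell2^b)^{\tau/2}$ choices of $(S,\alpha)$. Hence the fraction of $B$ that fails some required inequality is at most
$$2\sum_{\tau\ge1}\big(16\,\ell^{3.5}\,2^{-0.19b}\big)^\tau<\tfrac12.$$

Let $y$ satisfy all the required inequalities. For $S$ disjoint from $I\cup J$, Fourier inversion gives
$$\Pr[x_S=\alpha,\ z(x,y)_J=\zeta]=2^{-|J|}\sum_{T\subseteq J}\pm\,h_{S,\alpha,T}(y_T).$$
For $S=\emptyset$, the term $T=\emptyset$ equals $+1$. The other terms have total absolute value at most $\sum_{\tau\ge1}4^{-\tau}=\frac13$. So $\Pr[z(x,y)_J=\zeta]\ge\frac23\,2^{-|J|}$.

For $\sigma\ge1$, there are at most $\ell^{2\sigma}$ terms with $\tau<2\sigma$, each of absolute value at most $2^{-0.89b\sigma}$. By (4), the remaining terms total at most $\frac13\,2^{-0.89b\sigma}$. Therefore
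$$\Pr[x_S=\alpha\mid z(x,y)_J=\zeta]\le\tfrac32\big(\ell^{2\sigma}+\tfrac13\big)2^{-0.89b\sigma}\le2^{-0.8b\sigma}.\qquad∎$$

**Proof of Lemma 4.** Replace $A$ and $B$ by $A'$ and $B'$. This raises the potential by at most $2$, and both sets are now $0.89$-dense outside $I$. The players take turns restoring density. Before each round, the following invariants hold.

- On $A\times B$, the value $z(x,y)_I$ is constant and safe.
- The sets $A$ and $B$ are constant on subsets $I_A$ and $I_B$ of $I$, respectively.
- Outside $I$, the set of the active player is $0.8$-dense, and the other set is $0.89$-dense.

Initially $I_A=I_B=I$. We track the quantity $D(A,I_A)+D(B,I_B)+\frac b{20}|I|$. A round in which Bob is active has four steps, and Alice's rounds are symmetric.

1. Keep only the elements of $B$ that are balanced for $A$. By Lemma 7, this raises the tracked quantity by at most $1$.
2. Keep only the elements of $B$ with the most common value on $I$, and set $I_B=I$. This does not raise the deficiency.
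3. Apply Observation 6(b) to $B$ with $\rho=0.9$. This fixes a further set $J$. Add $J$ to $I_B$ and to $I$. The deficiency of $B$ drops by at least $0.1b|J|$, so the tracked quantity drops by at least $0.05b|J|$.
4. If $J\ne\emptyset$, extend the safe assignment to $J$ by some value $\zeta$. Pick any $y\in B$, and keep only the $x\in A$ with $z(x,y)_J=\zeta$. Since $y$ is balanced, this raises the tracked quantity by at most $|J|+1$, and leaves $A$ $0.8$-dense outside the new $I$.

All $y\in B$ agree on $J$, so the invariants now hold with Alice active. Stop after the earliest round, other than the first, in which $J=\emptyset$. Such a round occurs because $I$ grows in every round with $J\neq\emptyset$. At that point both sets are constant on $I$ and $0.9$-dense outside it, so they form a state.

A round with $J\ne\emptyset$ changes the tracked quantity by at most $2+|J|-0.05b|J|\le0$. At most two rounds have $J=\emptyset$. So the quantity never exceeds $\Psi+4\le bw/20$. Deficiencies are nonnegative, so $|I|\le w$ after every execution of Step 3. This justifies the extension in Step 4. ∎

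### 3.2 Renewing a State

The players must agree on a small set of coordinates to fix. When one player fixes a coordinate, the other must fix it too, and this may force her to fix still more. We show that almost every input comes with a strategy that keeps this exchange short.

Fix $X$ and $f$, and put $\lambda=\log(4\ell)\le b/80$. We define two notions together, by downward induction on $|I|$. Here $d$ is a real number, which we call the *budget*.

An input $x\in X$ is *$(I,d)$-settled* if both of the following hold.

- **(i)** Some $A\subseteq\{x'\in X:x'_I=x_I,\ f(x')\le f(x)\}$ is $0.9$-dense outside $I$ and has $D(A,I)\le d+1$.
- **(ii)** For every nonempty $K\subseteq[\ell]\setminus I$, the input $x$ is $(I\cup K,\ d+\lambda|K|)$-good.

An input $x\in X$ is *$(I,d)$-good* if it is $(I\cup J,\ d-\frac b{20}|J|)$-settled for some $J\subseteq[\ell]\setminus I$, possibly empty.

Thus a coordinate imposed by the other player adds $\lambda$ to the budget. A coordinate of one's own choice uses up the larger amount $b/20$.

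**Lemma 8.** *For all $I$, $d$ and $\alpha\in\Lambda^I$, fewer than $2^{b(\ell-|I|)-d}$ inputs $x\in X$ with $x_I=\alpha$ fail to be $(I,d)$-good.*

*Proof.* We use downward induction on $|I|$. Let $T$ be the set of these inputs, and suppose that $|T|\ge2^{b(\ell-|I|)-d}$. Apply Observation 6(b) to $T$ with $\rho=0.95$, obtaining a set $J$ and a subset $T'$. Put $I'=I\cup J$ and $d'=d-\frac b{20}|J|$. Then $T'$ is constant on $I'$, is $0.95$-dense outside $I'$, and satisfies
$$|T'|\ge2^{b(\ell-|I'|)-d'}.$$

Apply the induction hypothesis to $I'\cup K$, for every nonempty $K\subseteq[\ell]\setminus I'$ and each of the $2^{b|K|}$ values on $K$. The number of $x\in T'$ that violate (ii) for $(I',d')$ is then at most
$$\sum_{K\ne\emptyset}2^{b|K|}\,2^{b(\ell-|I'|-|K|)-d'-\lambda|K|}\le|T'|\sum_{j\ge1}\big(\ell\,2^{-\lambda}\big)^j=\frac{|T'|}3.$$

Let $A$ consist of the $\lceil|T'|/2\rceil$ elements of $T'$ with the smallest values of $f$. By Observation 6(a), $A$ is $0.9$-dense outside $I'$. It also has $D(A,I')\le d'+1$. At least half of the elements $x\in T'$ have $f(x)\ge\max_A f$, and for each of them $A$ establishes (i).

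So some $x\in T'$ satisfies both (i) and (ii) for $(I',d')$. This $x$ is $(I,d)$-good, contrary to $x\in T$. ∎

**Proof of Lemma 5.** Let $X'$ be the set of $(\emptyset,\Delta)$-good inputs. Define $Y'$ in the same way from $Y$ and $g$. Lemma 8 bounds the number of omitted inputs.

Alice maintains a pair $(I_A,d_A)$ for which $x$ is settled, and Bob maintains $(I_B,d_B)$ for $y$. At the start, each player announces a set $J$ that shows his or her input to be $(\emptyset,\Delta)$-good. This defines the initial pairs.

While $I_A\ne I_B$, one player moves. Alice moves if $K=I_B\setminus I_A$ is nonempty. By (ii), $x$ is $(I_A\cup K,\ d_A+\lambda|K|)$-good. She announces a set $J$ that shows this, adds $K\cup J$ to $I_A$, and changes $d_A$ by $\lambda|K|-\frac b{20}|J|$. If $K$ is empty, Bob moves in the same way.

Every move enlarges one of the two sets, so eventually $I_A=I_B=I$. The players then send $x_I$ and $y_I$. Let $A$ and $B$ be the sets given by (i).

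Every element of $I$ was announced by at least one player, and was imposed on each player at most once. Therefore
$$D(A,I)+D(B,I)\le d_A+d_B+2\le2(\Delta+1)+2\lambda|I|-\tfrac b{20}|I|.$$
Using $2\lambda\le b/40$, we get
$$\tfrac b{20}|I|\le\Psi(A,B,I)\le2(\Delta+1)+\tfrac b{40}|I|.$$
Hence $|I|\le80(\Delta+1)/b$ and $\Psi(A,B,I)\le4(\Delta+1)$.

It remains to count bits. There are at most $2|I|+2$ announcements, with at most $2|I|$ elements in total. Use $\lceil\log\ell\rceil+1$ bits per element and one bit to end each announcement. This takes at most $b|I|+2$ bits. Sending $x_I$ and $y_I$ takes $2b|I|$ more. The total is at most $240(\Delta+1)+2\le242(\Delta+1)$. ∎

## 4 Pruning in Sparse Graphs

We now show that backtracking algorithms produce pruning certificates, and that certificates produce cutting planes refutations. Theorem 2 then follows by taking many copies of the hard graph.

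### 4.1 From Algorithms to Certificates

Consider the algorithm of [13] on a graph without a $k$-clique. A recursive call searches an ordered candidate set $U$ for a $c$-clique. For each edge $(u,v)$ of $G[U]$, let $C(u,v)$ be the set of common neighbors in $U$ that lie between $u$ and $v$. The call either recurses on $(C(u,v),c-2)$, or skips the edge because fewer than $c-2$ candidates lie between its endpoints.

We check by induction that the call makes $(U,c)$ available. If $c\le2$, then $G[U]$ has no $c$-clique and is therefore $(c-1)$-colorable. Otherwise, every claim $(C(u,v),c-2)$ is available, by induction or because the set is too small.

Let $U_u$ be the set of neighbors of $u$ in $U$ that come after $u$. Vertex steps on the elements $v\in U_u$, in increasing order, give $(U_u,c-1)$. Vertex steps on the elements $u\in U$, in decreasing order, then give $(U,c)$.

This uses one step per vertex and per edge of $G[U]$. Below the top level, that is $O(s^2)$ steps per call. The variant of [13] for community degeneracy adds one edge step per edge of $G$. So a run with $R$ calls gives a certificate with $O(n+m+Rs^2)$ steps, however the calls are scheduled.

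The vertex-based algorithms [7, 9, 25] use one vertex step per branch. Coloring bounds [27] and stored results [23] are the two ways in which a claim becomes available. Extending the clique by a motif of $j$ vertices corresponds to $j$ nested levels of vertex steps.

### 4.2 From Certificates to Refutations

**Lemma 9.** *A pruning certificate with $R$ steps for an $n$-vertex graph gives a cutting planes refutation of (1) with $O((R+1)n^2)$ lines.*

*Proof.* We maintain the line $t_u+t_v\le1$ for every non-edge of the current graph, and the line $t(U)\le c-1$ for every recorded claim $(U,c)$. If $Z$ is a set of current non-neighbors of $v$ with $v\notin Z$, adding $|Z|$ lines gives
$$M(v,Z):\qquad t(Z)+|Z|\,t_v\le|Z|.$$
This inequality says that $t_v=1$ forces $t(Z)=0$.

*Available claims.* A claim implied by a recorded claim takes one line. For a coloring, build each color class one vertex at a time: $t(C)\le1$ and $M(v,C)$ imply $t(C\cup\{v\})\le1$. Adding over the classes gives $t(U)\le c-1$, with $O(n^2)$ lines in total.

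*Vertex step.* Let $Z=U\setminus(N'(v)\cup\{v\})$. The lines $M(v,Z)$ and $t(U\cap N'(v))\le c-2$ imply
$$t(U)\le c-1+n(1-t_v).$$
Together with $t(U\setminus\{v\})\le c-1$, this implies $t(U)\le c-1$.

*Edge step.* Add the inequalities $M$ for all the non-neighbors of $u$ and for all the non-neighbors of $v$. The sum and $t(N'(u)\cap N'(v))\le k-3$ imply
$$t(V)\le k-1+n(2-t_u-t_v).$$
Together with $t(V)\ge k$, this implies $t_u+t_v\le1$.

At the end, $(V,k)$ is available. This gives $t(V)\le k-1$, which contradicts $t(V)\ge k$. ∎

### 4.3 Disjoint Copies

**Proof of Theorem 2.** Let $G_0$ be the graph of Theorem 1 on $s$ vertices, and let $G$ consist of $q$ disjoint copies of it. Then $G$ has degeneracy less than $s$ and $m\le qs^2$ edges.

Fix a certificate for $G$ and one copy, with vertex set $W$. Keep only the steps on vertices and edges of this copy, and replace each claim $(U,c)$ by $(U\cap W,c)$. We show by induction on the steps that whenever $(U,c)$ is available in the original certificate, $(U\cap W,c)$ is available in the restricted one.

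Colorings restrict to $W$, and steps inside $W$ remain valid. Edge steps outside $W$ have no effect on the copy. A vertex step on $v\notin W$ records a claim whose restriction equals the restriction of its premise $(U\setminus\{v\},c)$, which is already available. This completes the induction.

So the steps inside $W$ form a certificate for $G_0$. By Theorem 1 and Lemma 9, there are at least $s^{\varepsilon k-3}$ of them for large $s$. Every step belongs to exactly one copy, so the certificate for $G$ has at least
$$q\,s^{\varepsilon k-3}\ge m\,s^{\varepsilon k-5}$$
steps. Halving $\varepsilon$ and increasing $k_0$ proves the theorem. ∎

## 5 Conclusion and Future Work

We proved that excluding a $k$-clique takes $n^{\Omega(k)}$ lines in resolution and in cutting planes, and $m\,s^{\Omega(k)}$ pruning steps in $s$-degenerate graphs. For $k$ up to a fixed power of $s$, new branching orders, larger motifs, coloring bounds and memoization can improve the known work bounds by at most a constant factor in the exponent.

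We do not settle three natural questions. Our graphs are constructed for the purpose, so does the same bound hold for Erdős–Rényi graphs? Can the constant $\varepsilon$ be brought close to $1$? Finally, does a bound of $(s/k)^{\Omega(k)}$ hold all the way up to $k=\Theta(s)$? Our method would need a lifting theorem with constant $b$ for that range.
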